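# The posterior of the number of components in a normal mixture: exact rates and a square-root law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact order of the marginal likelihood, and hence of the posterior odds on the number of components, for univariate normal mixtures with unknown means and variances. The result includes the logarithmic factors and holds for every true order, every larger fitted order and every Dirichlet parameter. The penalty for $r$ surplus components grows like $\sqrt r\log n$, not $r\log n$. We also find the exact threshold on the Dirichlet parameter below which surplus components are emptied. It tends to zero as $r$ grows, so the Rousseau–Mengersen rule does not extend to this model. In dimension $d$, the penalty for $k$ components grows like $k^{d/(d+1)}\log n$, and we find the sharp constant.

## 1. Introduction

### 1.1 Setting

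Let $\varphi_\theta$ be the normal density on $\mathbb R^d$ with mean and covariance $\theta=(\mu,V)$. Put
$$q=d(d+1)/2,\qquad p=d+q,\qquad D=d+2q=d(d+2).$$
A mixture with parameter $\omega=(w_j,\theta_j)_{j\le k}$ has law $P_\omega$ and density $\varphi_\omega=\sum_j w_j\varphi_{\theta_j}$. The data $X_1,\dots,X_n$ are i.i.d. from a law $P_*$ with density $\varphi_*=\sum_{i\le k_0}w_i^*\varphi_{\theta_i^*}$, where the $w_i^*$ are positive and the $\theta_i^*$ are distinct.

Given $k$, the prior $\Pi$ satisfies the following assumption.

**(P)** The weights are Dirichlet$(\alpha,\dots,\alpha)$ and independent of the $\theta_j$. There is a neighbourhood $\Theta$ of $\{\theta_1^*,\dots,\theta_{k_0}^*\}$ such that every subfamily $(\theta_j)_{j\in J}$ has a density bounded above and away from zero on $\Theta^J$.

We impose no compactness or tail condition. Thus (P) covers conjugate priors and the hierarchical prior of Richardson and Green (1997) with fixed hyperparameters.

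The posterior of the number of components is $\pi(k\mid X)\propto\pi(k)f_k$. We study it through $Z_k$, where
$$f_k=\int\prod_{i\le n}\varphi_\omega(X_i)\,d\Pi(\omega),\qquad Z_k=f_k\Big/\prod_{i\le n}\varphi_*(X_i).$$
Limits in probability are taken as $n\to\infty$ with $k$ fixed. We write $Y_n\asymp_P a_n$ if both $Y_n/a_n$ and $a_n/Y_n$ are bounded in probability.

### 1.2 Previous results

Nobile (2004) derived inequalities linking the $f_k$. He asked how far the posterior of $k$ reflects the Dirichlet prior and empty components rather than the data. His example was the Richardson–Green normal mixture. Consistency results for $k$ go back to Nobile (1994); see also Guha, Ho and Nguyen (2021). The following is known about rates.

**General form.** Under compactness and analyticity conditions, Watanabe (2009) shows that $Z_k\asymp_P n^{-\lambda}(\log n)^\nu$. The *learning coefficient* $\lambda$ and its multiplicity $\nu+1$ are defined through a resolution of singularities. Exact values are known for some simpler mixtures, such as univariate normals with known variance (Aoyagi 2010) and two multinomials (Watanabe and Watanabe 2022).

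**Unknown variances.** The available bounds on $\lambda$ are upper bounds linear in $k$ (Yamazaki and Watanabe 2003; Drton and Plummer 2017). Drton and Plummer use such bounds in place of $\lambda$ when they apply their singular BIC to the galaxy data. Robert and Rousseau (2016) name the need to know $\lambda$, and the need for compactness, as limitations of that method.

**Strongly identifiable families.** Chambaz and Rousseau (2008) bound the probability of overestimating $k$. Rousseau and Mengersen (2011) show that surplus components are emptied when $\alpha<p/2$. This rule is widely used for normal mixtures (van Havre et al. 2015; Malsiner-Walli et al. 2016). Its identifiability hypothesis fails for them, because $\varphi_\theta$ solves the heat equation.

**Worst-case cancellation.** Ho and Nguyen (2016) studied this failure. Zhang and Zhang (2026) proved their conjecture that, with $r$ surplus components, the worst-case order of cancellation is $2r+2$. This corresponds to the parameter rate $n^{-1/(4r+4)}$, but it does not determine the marginal likelihood.

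### 1.3 New results

For $r\ge1$ define
$$g(r)=\min_{L\in\{4,5,\dots\}}\Big\{\frac{3r}{L}+\frac{(L-2)(L-3)}{2L}\Big\}=\sqrt{6r}-\frac52+O(r^{-1/2}).\tag{1}$$
The minimum is attained at $L(r)$, the largest integer $L$ with $L(L-1)\le6(r+1)$. Let $\tau(r)=1$ if equality holds there, and $\tau(r)=0$ otherwise. By (1), $g(r)/r$ is strictly decreasing. Put $\gamma(0)=\nu(0)=0$ and
$$\gamma(r)=\min\{\alpha r,\,g(r)\},\qquad 
\nu(r)=\begin{cases}0,&\alpha r<g(r),\\ 1+\tau(r),&\alpha r=g(r),\\ \tau(r),&\alpha r>g(r).\end{cases}$$

**Theorem 1.** *Let $d=1$ and $k=k_0+r$ with $r\ge0$. Then*
$$Z_k\asymp_P n^{-(3k_0-1+\gamma(r))/2}\,(\log n)^{\nu(r)}.$$
*In particular, if $\pi(k_0)$ and $\pi(k)$ are positive,*
$$\frac{\pi(k\mid X)}{\pi(k_0\mid X)}\asymp_P n^{-\gamma(r)/2}(\log n)^{\nu(r)}.$$
*For $k<k_0$, $Z_k=O_P(e^{-cn})$ for some $c>0$.*

The table shows the first cases. The choice $\alpha=1$ is that of Richardson and Green.

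| $r$ | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|
| $L(r)$ | 4 | 4 | 5 | 6 | 6 | 7 |
| $g(r)/r$ | 1 | 7/8 | 4/5 | 3/4 | 7/10 | 2/3 |
| odds when $\alpha=1$ | $n^{-1/2}\log^2n$ | $n^{-7/8}$ | $n^{-6/5}$ | $n^{-3/2}\log n$ | $n^{-7/4}$ | $n^{-2}\log n$ |

The next theorem describes where the posterior puts the surplus components. Write $\|(\mu,V)\|=(|\mu|^4+|V|^2)^{1/4}$.

**Theorem 2.** *Let $d=1$, $k=k_0+r$ with $r\ge1$, and $B_n\to\infty$. Given $k$, the posterior probability of the following event tends to one in probability.*

1. *If $\alpha<g(r)/r$: the $r$ smallest weights are at most $B_nn^{-1/2}$.*
2. *If $\alpha>g(r)/r$: all $k$ weights exceed $1/B_n$, and for some $i$ and some set $J$ of $r+1$ components,*
$$B_n^{-1}n^{-1/(2L(r)-2\tau(r))}\le\max_{j\in J}\|\theta_j-\theta_i^*\|\le B_nn^{-1/(2L(r))}.$$

So the critical value of $\alpha$ is $g(r)/r\sim\sqrt{6/r}$, rather than $p/2=1$. For example, $\alpha=1/2$ empties all surplus components if $r\le13$ and none if $r\ge15$. In the second regime the components merge at a rate with exponent about $1/\sqrt{24r}$, compared with the worst-case exponent $1/(4r+4)$.

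Theorem 1 also settles the large-sample form of Nobile's question about empty components. Let $H$ be the number of nonempty components.

**Corollary.** *Let $d=1$, let the $\theta_j$ be i.i.d. with a law not depending on $k$, and let $\pi$ have finite support containing $k_0$. Then $\Pr(H=k\mid X)/\pi(k\mid X)\to1$ in probability for every $k\ge k_0$ in the support.*

**Theorem 3.** *Fix $d\ge1$, $\alpha$ and $P_*$.*

1. *There is a constant $C$ such that, for every sufficiently large $k$, with probability tending to one,*
$$\left|\frac{-\log Z_k}{\log n}-\frac{\big((d+2)!\,k\big)^{d/(d+1)}}{2\,d!}\right|\le Ck^{(d-1)/(d+1)}.$$
2. *For such $k$ and every $\kappa>0$, the posterior probability that more than $Ck^{d/(d+1)}/\kappa$ weights lie below $n^{-\kappa}$ tends to zero in probability.*
3. *If $d\ge2$, then*
$$Z_{k_0+1}\asymp_Pn^{-(k_0(p+1)-1+\min\{\alpha,p/2\})/2}(\log n)^{\mathbf 1\{\alpha=p/2\}}.$$

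Thus in no dimension does a fixed $\alpha>0$ empty the surplus components for all $k$. For $d\ge2$ and $r\ge2$ we obtain only the leading term in $k$ of the exponent, not its exact value.

### 1.4 Where the formula comes from

Let $d=1$ and $\delta=n^{-1/2}$. Placing $r$ components within distance $\epsilon$ of a true one costs prior mass $\epsilon^{3r}$. The $\ell$th moment then has an error of natural size $\epsilon^\ell$, and reducing this error to $\delta$ costs a factor $\delta/\epsilon^\ell$. Taking $\epsilon=\delta^{1/L}$ and tuning the moments $3\le\ell<L$ gives (1). The main work is to show that no other configuration, with several scales or with small weights, does better than $\min\{\alpha r,g(r)\}$.

Throughout, $\delta>0$ is small and $T=\log_2(1/\delta)$. The constants in $\lesssim$ and $\asymp$ do not depend on $n$, $\delta$ or the dyadic indices used below.

## 2. Heat polynomials and the moment map

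For $\theta=(\mu,V)\in\mathbb R^p$, with $V$ any symmetric matrix, define $h_\beta$ by
$$\exp(\mu\cdot t+t^\top Vt/2)=\sum_\beta h_\beta(\theta)\,t^\beta/\beta!.$$
With $s\circ\theta=(s\mu,s^2V)$, we have
$$h_\beta(s\circ\theta)=s^{|\beta|}h_\beta(\theta),\qquad h_\beta(\theta+\theta')=\sum_{\beta'\le\beta}\binom{\beta}{\beta'}h_{\beta'}(\theta)h_{\beta-\beta'}(\theta').\tag2$$
The polynomials $h_\beta(x,-I)$ are the Hermite polynomials. For $d=1$ we have $\partial_\mu h_\ell=\ell h_{\ell-1}$ and
$$h_\ell(\mu,v)=\mu^{\ell\bmod2}\prod_{i\le\ell/2}(\mu^2+x_{\ell i}^2v),\tag3$$
where the $x_{\ell i}$ are the distinct positive zeros of the $\ell$th Hermite polynomial.

In the next two lemmas $d=1$. The first uses Sturm's principle that heat flow destroys multiple zeros. Kalai, Moitra and Valiant (2010) used a related zero count for normal mixtures.

**Lemma 1.** *Let $i\ge0$ be even, and let $\theta_1,\dots,\theta_s$ be distinct nonzero points of $\mathbb R^2$, with $s\ge1$. Then $Q\mapsto(Q(\theta_j),\partial_\mu Q(\theta_j))_{j\le s}$ is a bijection from $\operatorname{span}(h_i,\dots,h_{i+2s-1})$ onto $\mathbb R^{2s}$. Consequently, if all $u_j>0$, the sums $\sum_ju_jh_\ell(\theta_j)$ cannot vanish for all $\ell\in[i,i+2s-1]$.*

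*Proof.* Let $Q\ne0$ lie in the span. Its degree in $\mu$ does not depend on $v$ and is at most $i+2s-1$.

Suppose $\mu_0$ is a real zero of $Q(\cdot,v_0)$ of multiplicity $m$. By (2) and $h_\ell(\mu,0)=\mu^\ell$,
$$Q(\mu_0+\mu,v_0+v)=\sum_{\ell\ge m}c_\ell h_\ell(\mu,v),\qquad c_m\ne0.$$
Hence $|v|^{-m/2}Q(\mu_0+|v|^{1/2}y,\,v_0+v)\to c_mh_m(y,\pm1)$ as $v\to0\pm$. By (3), both limits have $m$ simple complex zeros. All are real for the sign $-$, and only $m\bmod2$ are real for the sign $+$.

By Hurwitz's theorem and conjugation symmetry, the number of real zeros near $\mu_0$ falls by $2\lfloor m/2\rfloor$ as $v$ increases through $v_0$. Nonreal zeros stay nonreal for nearby $v$. So the total number of real zeros, counted with multiplicity, is nonincreasing in $v$. Summing over any finite set of real zeros of $Q$ gives
$$\sum 2\lfloor m/2\rfloor\le i+2s-1.$$
The origin contributes at least $i$, so $Q$ cannot also have $s$ other multiple zeros. The map is therefore injective, and hence bijective.

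For the last assertion, choose $Q$ with $Q(\theta_j)=1$ for all $j$. ∎

The next lemma is the key estimate. It is uniform over all relative sizes of the weights and displacements.

Fix $m\ge1$ and $R\ge3m$, and put $M_\ell=\sum_{j\le m}w_jh_\ell(\theta_j)$. For $a,b\in\mathbb N_0^m$, the *box* $(a,b)$ is the set where
$$2^{a_j}w_j\in[\tfrac12,1],\qquad 2^{b_j}\|\theta_j\|\in[\tfrac12,1]\qquad(j\le m).$$
Put $E_\ell=\min_j(a_j+\ell b_j)$, which is nondecreasing in $\ell$.

**Lemma 2.** *Uniformly over boxes:*

1. $\max_{1\le\ell\le R}2^{E_\ell}|M_\ell|\gtrsim1$.
2. *The fraction of the Lebesgue volume of the box on which $\max_{1\le\ell\le R}|M_\ell|\le\delta$ is at most $C\,2^{-\sum_{\ell=1}^R(T-E_\ell)_+}$.*

*Proof.* Rescale by $w_j=2^{-a_j}u_j$ and $\theta_j=2^{-b_j}\circ\zeta_j$. Then $y=(u_j,\zeta_j)_j$ ranges over a fixed compact set $\Omega$, and
$$2^{E_\ell}M_\ell=F_\ell(A,y):=\sum_jA_{\ell j}u_jh_\ell(\zeta_j),\qquad A_{\ell j}=2^{E_\ell-a_j-\ell b_j}.$$
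Let $\mathcal A\subset[0,1]^{R\times m}$ be the closure of the set of these matrices. Every row of every $A\in\mathcal A$ has an entry equal to 1.

**Claim.** *At each $(A,y)\in\mathcal A\times\Omega$, some $F_\ell$ is nonzero. If $\Lambda$ is the first such index, then $d_yF_1,\dots,d_yF_{\Lambda-1}$ are linearly independent.*

*Step 1: groups of comparable scale.* Write $A$ as a limit along boxes for which each $b_i-b_j$ is constant or tends to $\pm\infty$. Put $i$ and $j$ in the same *group* if $b_i-b_j$ is constant. Call the group of $i$ *finer* than that of $j$ if $b_i-b_j\to+\infty$. Call a group $\Gamma$ *active at* $\ell$ if $A_{\ell j}>0$ for some $j\in\Gamma$. Before the limit,
$$A_{\ell j}A_{\ell'i}=2^{-(\ell'-\ell)(b_i-b_j)}A_{\ell i}A_{\ell'j}.$$
Passing to the limit gives two facts.

- **(a)** If $\Gamma$ is active at $\ell$, no finer group is active at any $\ell'>\ell$.
- **(b)** If $\Gamma$ is active somewhere, then $A_{\ell j}=\kappa_\ell\eta_jt_j^\ell$ for $j\in\Gamma$. Here $t_j>0$, the $\eta_j\ge0$ are not all zero, and $\kappa_\ell\ge0$ is positive exactly when $\Gamma$ is active at $\ell$.

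By (b), $\Gamma$ contributes $\kappa_\ell S_\ell$ to $F_\ell$, where
$$S_\ell=\sum_{j\in\Gamma}\eta_ju_jh_\ell(t_j\circ\zeta_j).$$
This is the integral of $h_\ell$ against a positive measure on $s$ distinct nonzero points, with $1\le s\le|\Gamma|$.

Some group is active at each index. So (a) implies that each group is active on an interval, and that it is the only active group in the interior of that interval.

*Step 2: some $F_\ell$ is nonzero.* Suppose all vanish. The indices at which $\Gamma$ alone is active form an interval on which $S_\ell=0$. By Lemma 1, this interval has at most $2s\le2|\Gamma|$ elements.

An index at which several groups are active is the last active index of the finest of them. So there are at most $m-1$ such indices. Altogether $R\le3m-1$, a contradiction.

*Step 3: independence.* Suppose $\sum_{\ell<\Lambda}\xi_\ell\,d_yF_\ell=0$ with $\xi\ne0$. Let $\ell_0$ be the first index with $\xi_{\ell_0}\ne0$, and let $\Gamma$ be the finest group active at $\ell_0$. Put $Q=\sum_\ell\xi_\ell\kappa_\ell h_\ell\ne0$, and let $\ell_1$ be its highest index.

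Differentiating in $u_j$ and in the first coordinate of $\zeta_j$ shows that $Q=\partial_\mu Q=0$ at the $s$ points of $\Gamma$. With $i=2\lfloor\ell_0/2\rfloor$, Lemma 1 gives $\ell_1\ge i+2s>\ell_0$.

The group $\Gamma$ is active at $\ell_0$ and at $\ell_1$. By (a) and the choice of $\Gamma$, it is the only active group on $[\ell_0,\ell_1-1]$. So $S_\ell=0$ on that interval. Integrating $\partial_\mu Q$ against the measure of $\Gamma$ now gives
$$0=\sum_{\ell=\ell_0}^{\ell_1}\ell\,\xi_\ell\kappa_\ell S_{\ell-1}=\ell_0\,\xi_{\ell_0}\kappa_{\ell_0}S_{\ell_0-1}.$$
Thus $S_\ell=0$ on $[\ell_0-1,\ell_1-1]$, which contains $[i,i+2s-1]$. This contradicts Lemma 1 and proves the claim.

*Step 4: conclusion.* Part 1 follows by compactness.

For part 2, put $\delta_\ell=2^{E_\ell}\delta$. By the claim and the implicit function theorem, each point of $\mathcal A\times\Omega$ has a product neighbourhood on which $|F_\Lambda|\ge c>0$ and, uniformly in $A$,
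$$\operatorname{Leb}\{y:|F_\ell|\le\delta_\ell\text{ for all }\ell<\Lambda\}\lesssim\prod_{\ell<\Lambda}\min(1,\delta_\ell).$$
On this neighbourhood, $|F_\Lambda|\le\delta_\Lambda$ is impossible unless $\delta_\Lambda\ge c$. In that case $\delta_\ell\ge c$ for all $\ell\ge\Lambda$, so the product can be extended to all $\ell\le R$ at the cost of a constant. A finite cover finishes the proof. ∎

Part 1 has a consequence in every dimension. If $0\le w_j\le1$ and $\|\theta_j\|\le1$, then
$$\sum_{j\le m}w_j\|\theta_j\|^R\lesssim\max_{1\le|\beta|\le R}\Big|\sum_{j\le m}w_jh_\beta(\theta_j)\Big|.\tag4$$
For $d=1$, discard the zero terms and use $E_\ell\le E_R$. For general $d$, apply this to the projections $(\mu_j\cdot t,\,t^\top V_jt)$, for a finite set of unit vectors $t$ whose projections determine $(\mu,V)$.

## 3. From marginal likelihoods to volumes

Let $d$ be arbitrary, put $R=3k$, and fix a small $\epsilon_0>0$. Component $j$ belongs to *cluster* $i$ if $\|\theta_j-\theta_i^*\|\le\epsilon_0$. It is *far* if it belongs to no cluster. Define
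$$M_{i\beta}=\sum_{j\in\text{cluster }i}w_jh_\beta(\theta_j-\theta_i^*)-w_i^*\mathbf 1\{\beta=0\},\qquad\Delta(\omega)=\max_{i,\ |\beta|\le R}|M_{i\beta}|.$$
The far components have total weight at most $k_0\Delta$. Let $\mathcal N$ be the event that there are no far components.

Let $\rho(P,P')$ be the distance between the characteristic functions of $P$ and $P'$ in $L^2$ of the standard normal law.

**Lemma 3.** *On $\mathcal N$, $\chi^2(P_\omega\,\|\,P_*)\lesssim\Delta^2$. On the whole parameter space, $\rho(P_\omega,P_*)\gtrsim\Delta$.*

*Proof.* Near 0, the map $\theta\mapsto\varphi_{\theta_i^*+\theta}$ is smooth with values in $L^2(dx/\varphi_{\theta_i^*})$. Expand it along $s\mapsto s\circ\theta$, and identify the coefficients by Fourier transform. This gives
$$\varphi_{\theta_i^*+\theta}=\sum_{|\beta|\le R}\frac{h_\beta(\theta)}{\beta!}(-\partial_x)^\beta\varphi_{\theta_i^*}+O(\|\theta\|^{R+1}).$$
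If the members of cluster $i$ lie within $\epsilon\le\epsilon_0$ of $\theta_i^*$, then (4) yields
$$\sum_{j\in\text{cluster }i}w_j\varphi_{\theta_j}-w_i^*\varphi_{\theta_i^*}=\sum_{|\beta|\le R}\frac{M_{i\beta}}{\beta!}(-\partial_x)^\beta\varphi_{\theta_i^*}+O(\epsilon\Delta).\tag5$$
This holds in $L^2(dx/\varphi_{\theta_i^*})$, and hence in $L^1$. Since $\varphi_*\ge w_i^*\varphi_{\theta_i^*}$, the first assertion follows.

For the second, suppose $\rho/\Delta\to0$ along a sequence. We may assume that each $\theta_j$ converges in $\mathbb R^p$ or tends to infinity. Define $\Delta'$ like $\Delta$, but put in cluster $i$ only the components that converge to $\theta_i^*$. The remaining components have total weight at most $k_0\Delta'$. So $\Delta\lesssim\Delta'$, and $\rho/\Delta'\to0$.

Apply (5) to the new clusters, with $\epsilon\to0$. The signed measures $(P_\omega-P_*)/\Delta'$ are bounded in total variation. Along a subsequence they converge vaguely to
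$$\sum_iQ_i(x)\varphi_{\theta_i^*}(x)\,dx+P'.$$
Here the $Q_i$ are polynomials, not all zero. The measure $P'$ is a finite combination of possibly degenerate normal laws whose parameters differ from all the $\theta_i^*$. Components tending to infinity contribute zero.

Degenerate normal laws are singular, and distinct normal densities are linearly independent over the polynomials. So the limit is nonzero. But $\rho/\Delta'\to0$ forces it to vanish on all functions whose Fourier transform is smooth and compactly supported. These functions are dense in $C_0(\mathbb R^d)$, which is a contradiction. ∎

The next lemma is a version of the usual testing and prior-mass argument (Ghosal, Ghosh and van der Vaart 2000) that loses no logarithms.

**Lemma 4.** *Let $v(\delta)=\delta^{2\lambda}\log^\nu(1/\delta)$ with $\lambda>0$ and $\nu\ge0$, and put $v_n=v(n^{-1/2})$.*

1. *If $\Pi(\mathcal N,\,\Delta\le\delta)\gtrsim v(\delta)$, then $v_n/Z_k=O_P(1)$.*
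2. *If $\Pi(\Delta\le\delta)\lesssim v(\delta)$, then $Z_k=O_P(v_n)$. If also $\Pi(\mathcal E_n,\,\Delta\le tn^{-1/2})=o(v_n)$ for every fixed $t$, then the sets $\mathcal E_n$ contribute $o_P(v_n)$ to $Z_k$.*

*Proof.* (1) Fix $\eta>0$. On $\mathcal N\cap\{\Delta\le\eta n^{-1/2}\}$, the likelihood ratio has mean 1 and, by Lemma 3, variance at most $e^{C\eta^2}-1$. The same holds for its prior average over this set. So $Z_k$ exceeds half the prior mass of the set with probability at least $1-4(e^{C\eta^2}-1)$. This probability tends to 1 as $\eta\to0$.

(2) Let $\mathbb P_n$ be the empirical law of a sample from any law $P$. Then $E\rho(\mathbb P_n,P)\le n^{-1/2}$, and the bounded differences inequality gives
$$\Pr\{\sqrt n\,\rho(\mathbb P_n,P)\ge1+t\}\le e^{-t^2/2}.$$
Let $\mathcal D=\{\sqrt n\,\rho(\mathbb P_n,P_*)\le B\}$. Under $P_*$ this event has probability close to 1 when $B$ is large. By Fubini's theorem and Lemma 3, the contribution $Z(\mathcal E_n)$ satisfies
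$$E_*[\mathbf 1_{\mathcal D}Z(\mathcal E_n)]=\int_{\mathcal E_n}P_\omega^n(\mathcal D)\,d\Pi\le C_B\sum_{t=1}^\infty e^{-ct^2}\,\Pi(\mathcal E_n,\,\Delta\le tn^{-1/2}).\tag6$$
The probability in the $t$th term is at most $Ct^{2\lambda}v_n$. Both assertions follow from Markov's inequality and dominated convergence. ∎

If $k<k_0$, some cluster is empty, so $\Delta\ge\min_iw_i^*$. Then (6) proves the last assertion of Theorem 1.

We shall use one property of the Dirichlet law. Fix an assignment of the components to $k_0$ nonempty clusters, with $r_0$ components far. The cluster totals $W_i$ and the vectors of proportions within the clusters are mutually independent as blocks, and each vector of proportions is Dirichlet$(\alpha,\dots,\alpha)$. Moreover,
$$\Pr(|W_i-w_i^*|\le\delta\text{ for all }i)\asymp\delta^{k_0-1+\alpha r_0}.\tag7$$

## 4. A lower bound on the volume

Let $r=k-k_0\ge1$ and $N_\ell=\binom{d+\ell-1}{\ell}$. For scalars $a,b\ge0$ put
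$$\psi_T(a,b)=\alpha ra+Drb+\sum_{\ell=3}^RN_\ell\,(T-a-\ell b)_+.$$
For $y=(u_j,\zeta_j)_{j=1}^r$ put $S_\beta(y)=\sum_ju_jh_\beta(\zeta_j)$.

**Lemma 5.** *Let $4\le L\le R$. Suppose that $(S_\beta)_{3\le|\beta|<L}$ vanishes and has surjective differential at a point $y^*$ with all $u_j>0$ and all $\zeta_j$ of the form $(x_j,-I)$. Then $\mathcal N\cap\{\Delta\le C\delta\}$ contains disjoint sets, one for each $(a,b)\in\mathbb N_0^2$ with $a+Lb\ge T$, of prior mass*
$$\gtrsim\delta^{k_0(p+1)-1}\,2^{-\psi_T(a,b)}.$$

*Proof.* Put one component within Euclidean distance $\delta$ of each $\theta_i^*$ with $i\ge2$. Require all cluster totals to be within $\delta$ of their true values. This costs a factor $\asymp\delta^{(k_0-1)(p+1)}$.

Cluster 1 receives components $0,1,\dots,r$. Let $\eta=c_02^{-a}$ and $\epsilon=c_02^{-b}$, where $c_0$ is a small constant. For $y$ in a small fixed neighbourhood of $y^*$, give component $j\ge1$ the proportion $\eta u_j$ and the displacement $\epsilon\circ\zeta_j$ from $\theta_1^*$. Different pairs $(a,b)$ then give disjoint sets.

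Component 0 has proportion $u_0=1-\eta\sum_{j\ge1}u_j$. Give it the displacement $\epsilon\circ\zeta_0$, where $\zeta_0$ is the unique solution of
$$u_0h_\beta(\zeta_0)=-\eta S_\beta(y),\qquad|\beta|=1,2.$$
Then $\zeta_0$ is smooth in $(\eta,y)$ and vanishes at $\eta=0$. The moments of orders 1 and 2 of the normalized cluster are zero.

For $|\beta|\ge3$, $h_\beta$ has no constant or linear term. So the corresponding moment equals
$$\eta\,\epsilon^{|\beta|}\big(S_\beta(y)+\eta\,\tilde S_\beta(\eta,y)\big)$$
with $\tilde S_\beta$ smooth. For $|\beta|\ge L$ this is $O(\delta)$, because $a+Lb\ge T$.

For $3\le|\beta|<L$ and small $c_0$, the brackets form a submersion with a zero near $y^*$, uniformly in $\eta$. So all moments are $O(\delta)$ on a set of $y$ of measure $\gtrsim2^{-\sum_{\ell\ge3}N_\ell(T-a-\ell b)_+}$.

Finally, we may move $\theta_0$ by Euclidean distance up to $\delta$, which changes the moments by $O(\delta)$. This gives a factor $\delta^p$. The rescaling and the Dirichlet density give a factor $\asymp\eta^{\alpha r}\epsilon^{Dr}$. ∎

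## 5. The univariate case

In this section $d=1$, so $D=3$ and $N_\ell=1$.

### 5.1 A piecewise linear minimization

Let $r\ge1$ and $G(x)=3rx+\sum_{\ell=3}^R(1-\ell x)_+$. This function is convex. For $2\le j\le R$, its slope on $(\frac1{j+1},\frac1j)$ is $3(r+1)-j(j+1)/2$.

We have $L(1)=4$ and $L(r)\le2r$ for $r\ge2$, so $L(r)\le R$. Hence the minimum of $G$ is $g(r)$, and it is attained exactly on
$$I_r=\big[1/L(r),\ 1/(L(r)-\tau(r))\big].$$

For $a<1$ we have $\psi_1(a,b)=\alpha ra+(1-a)G(b/(1-a))$. For $a\ge1$ we have $\psi_1(a,b)=\alpha ra+3rb$. Therefore $\min\psi_1=\gamma(r)$, and the set of minimizers is
$$\mathcal F_r=\begin{cases}\{(1,0)\},&\alpha r<g(r),\\ \{0\}\times I_r,&\alpha r>g(r),\\ \text{the convex hull of these two sets},&\alpha r=g(r).\end{cases}$$
Its dimension is $\nu(r)$.

For vectors $a,b\in[0,\infty)^r$ define
$$\Phi_T(a,b)=\sum_{j=1}^r(\alpha a_j+3b_j)+\sum_{\ell=3}^R\max_{1\le j\le r}(T-a_j-\ell b_j)_+.$$
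A maximum is at least an average, so $\Phi_1\ge r^{-1}\sum_j\psi_1(a_j,b_j)\ge\gamma(r)$. Equality requires that every $(a_j,b_j)$ lie in $\mathcal F_r$, and that $(1-a_j-\ell b_j)_+$ not depend on $j$.

If $r\ge2$, then $I_r\subset(0,1/4]$, so $1-a-4b\ge0$ on $\mathcal F_r$. The cases $\ell=3,4$ then force all pairs $(a_j,b_j)$ to coincide. So for every $r\ge1$, the minimizers of $\Phi_1$ form the diagonal copy $\bar{\mathcal F}_r$ of $\mathcal F_r$.

On a polyhedron, a convex piecewise linear function grows at least linearly with the distance from its set of minimizers (Hoffman's bound). By homogeneity,
$$\Phi_T\ge\gamma(r)T+c\operatorname{dist}(\cdot,T\bar{\mathcal F}_r).$$
At most $CT^{\nu(r)}(1+t)^{2r}$ lattice points lie within distance $t$ of $T\bar{\mathcal F}_r$. Consequently,
$$\sum_{a,b\in\mathbb N_0^r}2^{-\Phi_T(a,b)}\lesssim\delta^{\gamma(r)}T^{\nu(r)}.\tag8$$
The terms at distance more than $t$ from $T\bar{\mathcal F}_r$ contribute at most $Ce^{-c't}$ times the right side.

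### 5.2 One cluster

Let $U_r(\delta)$ be the measure, under $\prod_{j=0}^rw_j^{\alpha-1}dw_j\,d\theta_j$, of the set where
$$\tfrac12\le\sum_jw_j\le1,\qquad\max_j\|\theta_j\|\le1,\qquad\max_{1\le\ell\le R}|M_\ell|\le\delta.$$
By homogeneity in $w$, this bounds, up to a constant, the corresponding measure with Dirichlet proportions. We claim that for $r\ge0$,
$$U_r(\delta)\lesssim\delta^{2+\gamma(r)}T^{\nu(r)}.\tag9$$

By symmetry, assume that $w_0$ is the largest weight. Then its dyadic index $a_0$ is bounded. The conditions on $M_1$ and $M_2$, together with the Cauchy–Schwarz inequality, give
$$\|\theta_0\|^2\lesssim\delta+\sum_{j\ge1}w_j\|\theta_j\|^2.$$
So only boxes with $b_0\ge b^*-C$ occur, where
$$2b^*=\min\Big\{T,\ \min_{j\ge1}(a_j+2b_j)\Big\}.$$
Now $(T-E_1)_+\ge T-b_0-C$ and $(T-E_2)_+\ge T-2b^*$. Therefore
$$3b_0+(T-E_1)_++(T-E_2)_+\ge2T+2(b_0-b^*)-C.$$

A box has measure $\asymp2^{-\sum_{j\ge0}(\alpha a_j+3b_j)}$. By Lemma 2, it contributes at most
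$$C\delta^2\,2^{-2(b_0-b^*)}\,2^{-\Phi_T},$$
where $\Phi_T$ is evaluated at the indices with $j\ge1$, and $\Phi_T=0$ if $r=0$. Summing over $a_0$ and $b_0$, and then using (8), proves (9).

### 5.3 Proof of Theorem 1

By Lemma 4, it suffices to prove the two volume bounds with
$$v(\delta)=\delta^{3k_0-1+\gamma(r)}\log^{\nu(r)}(1/\delta).$$

*Upper bound.* For small $\delta$, the event $\Delta\le\delta$ forces every cluster to be nonempty. Consider an assignment with $r_0$ far components and $r_i+1$ components in cluster $i$, so that $\sum_{i\ge0}r_i=r$. By (P), (7) and (9), its contribution to $\Pi(\Delta\le\delta)$ is at most
$$C\,\delta^{\,3k_0-1+\alpha r_0+\sum_{i\ge1}\gamma(r_i)}\;T^{\sum_{i\ge1}\nu(r_i)}.\tag{10}$$
Recall that $g(r)/r$ is strictly decreasing.

- Suppose $\alpha r\le g(r)$. Then $\gamma(r_i)=\alpha r_i$ for all $i\ge1$, and $\nu(r_i)=0$ unless $r_i=r$. So (10) is $O(v(\delta))$.
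- Suppose $\alpha r>g(r)$. Then $\alpha r_0+\sum_{i\ge1}\gamma(r_i)>g(r)$ unless one cluster has $r_i=r$. Assignments with such a cluster contribute $O(v(\delta))$. All others contribute $o(v(\delta))$.

The case $r=0$ is immediate from (10).

*Lower bound.* For $r=0$, use a Euclidean ball of radius $\delta$ about the true parameter. For $r\ge1$, we check the hypothesis of Lemma 5 with $L=L(r)$.

- If $r=1$, then $L=4$. The function $S_3=u(\mu^3+3\mu v)$ has a regular zero at $(u,\mu,v)=(1,0,-1)$.
- If $r\ge2$, let $(u_j,x_j)_{j\le r}$ be the Gauss–Hermite quadrature rule, as in the moment-matching constructions of Wu and Yang (2020) and Zhang and Zhang (2026). Then $S_1,\dots,S_{2r-1}$ vanish. Their differentials are independent by Lemma 1 with $i=0$. This suffices because $L(r)\le2r$.

Round the coordinates of the points of $T\mathcal F_r$ upward. This gives $\gtrsim T^{\nu(r)}$ lattice points with $a+Lb\ge T$ and $\psi_T\le\gamma(r)T+C$. Adding the masses from Lemma 5, and rescaling $\delta$ by a constant, gives $\Pi(\mathcal N,\,\Delta\le\delta)\gtrsim v(\delta)$. ∎

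### 5.4 Proof of Theorem 2

Fix $t$, put $\delta=tn^{-1/2}$, and choose $t_n\to\infty$ with $t_n=o(\log B_n)$. By the remark after (8), we can discard a part of $\{\Delta\le\delta\}$ of mass $o(v_n)$ so that the following holds on the rest. In each cluster $i$, the dyadic indices of the components other than the heaviest lie within $O(t_n)$ of $T\mathcal F_{r_i}$.

If $\alpha r<g(r)$, all these components have $a_j\ge T-O(t_n)$. The far components have weight $O(\delta)$. This gives event 1.

If $\alpha r>g(r)$, we can also discard all assignments except those with $r+1$ components in one cluster. In that cluster $a_j=O(t_n)$ and $\operatorname{dist}(b_j,TI_r)=O(t_n)$ for $j\ge1$. Also $b_0\ge b^*-C\ge T/L(r)-O(t_n)$. This gives event 2.

In each case, Lemma 4 shows that the complement of the event contributes $o_P(v_n)$ to $Z_k$, while $Z_k\asymp_Pv_n$. ∎

### 5.5 Proof of the Corollary

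Equations (35) and (48) of Nobile (2004) state that
$$f_k^\dagger=f_k+\sum_{j<k}(-1)^{k+j}\binom kja_{kj}f_j,\qquad \Pr(H=k\mid X)=\frac{f_k^\dagger}{\sum_j\pi(j)f_j}\sum_{j\ge k}\pi(j)\binom jka_{jk},$$
where
$$a_{kj}=\frac{\Gamma(k\alpha)\,\Gamma(j\alpha+n)}{\Gamma(j\alpha)\,\Gamma(k\alpha+n)}\asymp n^{-\alpha(k-j)}.$$
The sum over $j\ge k$ therefore tends to $\pi(k)$.

Since $\gamma(r)/r$ is nonincreasing and at most $\alpha$, we have $\gamma(r)-\gamma(r')\le\alpha(r-r')$ for $0\le r'<r$. Theorem 1 then gives $a_{kj}f_j/f_k\to0$ in probability for every $j<k$. So $f_k^\dagger/f_k\to1$, and the Corollary follows. ∎

## 6. Arbitrary dimension

The zero count of Lemma 1 is not available when $d\ge2$. We use a Fourier bound instead. It leads to a sublevel-set problem similar to those in Tarry's problem (see Basu et al. 2021), which we solve with jet schemes.

Fix $L\ge1$. Let $\mathcal P_\ell$ be the complex span of the $h_\beta$ with $|\beta|=\ell$, and let $\mathcal P=\bigoplus_{\ell\le L}\mathcal P_\ell$. Put
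$$N=\dim\mathcal P=\binom{L+d}d,\qquad\sigma=\sum_{\ell\le L}\ell N_\ell=\frac{dLN}{d+1}.$$
As $L\to\infty$,
$$N=\frac{L^d}{d!}+O(L^{d-1}),\qquad\frac\sigma D=\frac{L^{d+1}}{(d+2)!}+O(L^d).\tag{11}$$

Let $\mathcal O=\mathbb C[z]/(z^e)$. All dimensions below are over $\mathbb C$. We use the following known result.

**Fact.** *Let $F_1,\dots,F_m$ be real polynomials in $M$ variables that generate a nonzero proper ideal. Let $\mathcal X_e\subset\mathcal O^M$ be their common zero set. Their complex log canonical threshold equals $M-e^{-1}\dim\mathcal X_e$ for all sufficiently divisible $e$ (Mustață 2002). For every positive $c$ below this threshold, $(\max_j|F_j|)^{-c}$ is locally integrable on $\mathbb R^M$ (Saito 2007).*

### 6.1 Two dimension estimates

For $K\subset\mathcal P\otimes\mathcal O$, let $\mathcal V(K)\subset\mathcal O^p\cong\mathbb C^{pe}$ be its common zero set.

**Lemma 6.** *Let $K\subset\mathcal P\otimes\mathcal O$ be a $\mathbb C$-subspace such that $\mathcal V(K)$ is nonempty and has codimension at most $s$. Then*
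$$\dim K\le(\sigma/D+N)s+\sigma.$$

*Proof.* *Reduction to one degree.* Let $K_\ell\subset\mathcal P_\ell\otimes\mathcal O$ consist of the degree-$\ell$ parts of the elements of $K$ of degree at most $\ell$. Then $\dim K=\sum_\ell\dim K_\ell$. Also $K_0=0$, because $\mathcal V(K)$ is nonempty.

Give the coefficients of $\mu$ weight 1 and those of $V$ weight 2. Replacing equations by their top weighted forms cannot decrease the dimension of their zero set. So $\operatorname{codim}\mathcal V(K_\ell)\le s$. It suffices to prove, for $\ell\ge1$, that
$$\dim K_\ell\le N_\ell\big((\ell/D+1)s+\ell\big).\tag{12}$$

*Reduction to an invariant subspace.* Consider the subspaces of $\mathcal P_\ell\otimes\mathcal O$ of dimension $\dim K_\ell$ whose zero sets have codimension at most $s$. These zero sets are weighted cones, so their dimension equals their local dimension at 0. By upper semicontinuity of fibre dimension, these subspaces form a closed subset of the Grassmannian.

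This subset is invariant under $GL_d(\mathcal O)$, which acts by $(\mu,V)\mapsto(A\mu,AVA^\top)$. Under this action $h_\beta$ transforms like the monomial $x^\beta$. The matrices that are upper triangular modulo $z$ form a connected solvable subgroup. By Borel's fixed point theorem, we may assume that $K_\ell$ is invariant under this subgroup.

Invariance under constant diagonal matrices gives $K_\ell=\bigoplus_\beta K_\beta h_\beta$ with $K_\beta\subset\mathcal O$. Invariance under scalar matrices makes each $K_\beta$ stable under all units of $\mathcal O$, since every unit is an $\ell$th power. So $K_\beta=z^{o(\beta)}\mathcal O$ for some $0\le o(\beta)\le e$.

When $\beta_i\geq1$, the substitution $x_i\mapsto x_i+zx_j$ shows that moving one unit from $\beta_i$ to $\beta_j$ increases $o(\beta)$ by at most 1. Hence $\max o\le\min o+\ell$. Put $u=e-\max o$. Then
$$\dim K_\ell\le N_\ell(u+\ell),$$
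and on $\mathcal V(K_\ell)$ we have $h_\beta\equiv0\pmod{z^u}$ for all $|\beta|=\ell$.

*Bound on $u$.* By (3), at each point of $\mathcal V(K_\ell)$ the form
$$(\mu\cdot t)^{\ell\bmod2}\prod_{i\le\ell/2}t^\top(\mu\mu^\top+x_{\ell i}^2V)\,t$$
in the variables $t$ is divisible by $z^u$. Let $b$ be the $z$-order of $\mu$, and let $c_i$ be that of $\mu\mu^\top+x_{\ell i}^2V$, all capped at $e$. Choose a stratum of $\mathcal V(K_\ell)$ of codimension at most $s$ on which these orders are constant. Put $c=\max_i c_i$, with $c=0$ if $\ell=1$.

The conditions on $\mu$ and on a factor of order $c$ have codimension $db+qc$. So $db+qc\le s$.

The matrix $\mu\mu^\top$ is a linear combination of any two of the matrices $\mu\mu^\top+x_{\ell i}^2V$. So all the $c_i$ but one are at most
$$\min(c,2b)\le\frac{2(db+qc)}{d+2q}\le\frac{2s}D.$$
Orders of forms add under multiplication, by Gauss's lemma. Therefore
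$$u\le b+c+\frac\ell2\cdot\frac{2s}D\le(1+\ell/D)s,$$
which proves (12). ∎

Write $Q_\xi=\sum_{|\beta|\le L}\xi_\beta h_\beta$.

**Lemma 7.** *Let $m\ge\sigma/D+2N$, and let $\Theta\subset\mathbb R^p$ be bounded. Then for all $\delta>0$,*
$$\int_{|\xi|\le1}\operatorname{Leb}\{\theta\in\Theta:|Q_\xi(\theta)|\le\delta\}^m\,d\xi\lesssim\delta^{N-1}.$$

*Proof.* The left side is the volume of a sublevel set of the $m$ polynomials $Q_\xi(\theta_j)$ in the $N+mp$ variables $(\xi,\theta_1,\dots,\theta_m)$. By the Fact and Markov's inequality, it suffices to show that their threshold is at least $N$. This will follow if, for every $e$, the set
$$\mathcal X_e=\{(Q,\theta_1,\dots,\theta_m)\in(\mathcal P\otimes\mathcal O)\times(\mathcal O^p)^m:\ Q(\theta_j)=0\text{ for all }j\}$$
has dimension at most $mpe+\sigma$.

Let $W$ be an irreducible component of $\mathcal X_e$, and let $Y$ be the closure of its image in $\mathcal P\otimes\mathcal O$. By generic smoothness, there is a smooth dense open set $W^\circ\subset W$ that meets no other component and maps submersively into the smooth locus of $Y$.

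Fix $Q$ in the image of $W^\circ$. The fibre of $W^\circ$ over $Q$ is open in $\mathcal V(Q)^m$ and has pure dimension $\dim W-\dim Y$. Choose an irreducible component $\mathcal V_1\times\dots\times\mathcal V_m$ of $\mathcal V(Q)^m$ that meets this fibre. Suppose $\mathcal V_1$ has the least codimension, say $s$. Then
$$\dim W\le\dim Y+m(pe-s).\tag{13}$$

Let $\theta$ be a general point of $\mathcal V_1$. By submersivity, for each $Q'$ in the tangent space $T_QY$ there is a $\theta'\in\mathcal O^p$ with
$$Q'(\theta)+\nabla Q(\theta)\theta'=0.$$
The kernel of the $\mathcal O$-linear map $\nabla Q(\theta):\mathcal O^p\to\mathcal O$ contains the tangent space of $\mathcal V_1$ at $\theta$. So its image is an ideal of dimension at most $s$, and is therefore annihilated by $z^s$.

It follows that $K=z^sT_QY$ vanishes on $\mathcal V_1$. By Lemma 6,
$$\dim Y\le\dim K+Ns\le(\sigma/D+2N)s+\sigma\le ms+\sigma.$$
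With (13), this gives $\dim W\le mpe+\sigma$. ∎

### 6.2 Proof of Theorem 3, parts 1 and 2

We make two choices of $L$. By (11), each satisfies $L=((d+2)!\,k)^{1/(d+1)}+O(1)$. So in both cases
$$N=\frac{((d+2)!\,k)^{d/(d+1)}}{d!}+O\big(k^{(d-1)/(d+1)}\big).\tag{14}$$
For large $k$ we then have $4\le L\le R$ and $r\ge2N$. We may assume that the set $\Theta$ in (P) is bounded.

*Upper bound on the volume.* Let $L$ be the largest integer with $\sigma/D+2N+2N/\alpha\le k$. We show that $\Pi(\Delta\le\delta)\lesssim\delta^{N-2}$.

Fix an assignment with $r_0$ far components. If $\alpha r_0\ge N$, the bound follows from (7). Otherwise, label the remaining components $1,\dots,m$. Then $m\ge\sigma/D+2N$ and $\alpha m\ge N$.

Put $h=(h_\beta)_{|\beta|\le L}$. By (2), $\Delta\le\delta$ implies that $\sum_{j\le m}w_jh(\theta_j)$ lies within $C\delta$ of $h^*=\sum_iw_i^*h(\theta_i^*)$.

Multiply the weights by an independent Gamma$(k\alpha)$ variable. This produces i.i.d. Gamma$(\alpha)$ variables $u_j$. The multiplier lies within $\delta$ of 1 with probability $\asymp\delta$. By (P), the assignment therefore contributes at most
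$$C\delta^{-1}\Pr\Big(\Big|\sum_{j\le m}u_jh(\theta_j)-h^*\Big|\le C\delta\Big),$$
where the $\theta_j$ are now i.i.d. and uniform on $\Theta$.

By Esseen's concentration inequality, this probability is at most $C\int_{|\xi|\le1}|\phi(\xi/\delta)|^md\xi$, where $\phi$ is the characteristic function of $u_1h(\theta_1)$. Moreover,
$$|\phi(\xi/\delta)|\le E\big(1+Q_\xi(\theta_1)^2/\delta^2\big)^{-\alpha/2}\lesssim\sum_{i\ge0}2^{-\alpha i}\operatorname{Leb}\{\theta\in\Theta:|Q_\xi(\theta)|\le2^i\delta\}.$$
By Minkowski's inequality in $L^m$ and Lemma 7, the probability is at most
$$C\Big(\sum_{i\ge0}2^{-\alpha i}(2^i\delta)^{(N-1)/m}\Big)^m\lesssim\delta^{N-1}.$$
The series converges because $\alpha m\ge N$. This proves the upper bound.

*Lower bound on the volume.* Now let $L$ be the least integer with $\sigma\ge Dk$.

Every nontrivial combination of the Hermite polynomials $h_\beta(x,-I)$ with $3\le|\beta|<L$ has mean zero under the standard normal law, so it takes both signs. Hence 0 lies in the interior of the convex hull of the vectors $(h_\beta(x,-I))_{3\le|\beta|<L}$, $x\in\mathbb R^d$.

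By Steinitz's theorem, at most $2N$ of these vectors already have 0 in the interior of their convex hull. Add further points until there are $r$. Then 0 is a combination of the $r$ vectors with strictly positive weights, and the vectors span the space. So the hypothesis of Lemma 5 holds.

Take $a=0$ and $b=\lceil T/L\rceil$. Then
$$\psi_T(a,b)\le T\Big(\frac{Dr}L+\sum_{\ell\le L}N_\ell\Big(1-\frac\ell L\Big)\Big)+C=T\Big(N+\frac{Dr-\sigma}L\Big)+C\le NT+C.$$
Thus $\Pi(\mathcal N,\,\Delta\le\delta)\gtrsim\delta^{N+k_0(p+1)}$.

Part 1 follows from the two volume bounds, Lemma 4 and (14).

For part 2, the prior probability that at least $j$ weights lie below $n^{-\kappa}$ is $O(n^{-\alpha\kappa j})$. By Markov's inequality, this event contributes $O_P(n^{-\alpha\kappa j})$ to $Z_k$. By part 1, this is $o_P(Z_k)$ once $j>Ck^{d/(d+1)}/\kappa$ for a suitable $C$. ∎

### 6.3 Proof of Theorem 3, part 3

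A cluster with one component contributes a factor $\asymp\delta^p$. By (7), assignments with a far component therefore contribute $O(\delta^{k_0(p+1)-1+\alpha})$.

Otherwise one cluster has two components. Let their proportions be $1-w$ and $w\le1/2$, and their displacements $\theta_0$ and $\theta_0+(\mu,V)$. Pass from the moments of the normalized cluster to its formal cumulants $\kappa_1,\dots,\kappa_R$. The largest cumulant is comparable to the largest moment of order between 1 and $R$.

The pair $(\kappa_1,\kappa_2)$ is a translate of $\theta_0$, and the higher cumulants do not involve $\theta_0$. So integration over $\theta_0$ gives a factor $\asymp\delta^p$.

Regard $\mu$ and $V$ as a linear and a quadratic form. Put $y=1-2w$ and $U=3V+y\mu^2$; Kasahara and Shimotsu (2015) use a similar reparametrization. Expanding $\log(1-w+we^{\mu+V/2})$ gives
$$\kappa_3=w(1-w)\,\mu U,\qquad\kappa_4=w(1-w)\Big(\frac{U^2}3+\frac{4y}3\mu^2U-\frac{3+y^2}6\mu^4\Big).$$
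After division by $w(1-w)$, these have no common zero other than $\mu=U=0$, for any $y\in[0,1]$. Also $|\kappa_\ell|\lesssim w\|(\mu,U)\|^\ell$ for $\ell\ge3$. By homogeneity and compactness,
$$\max_{3\le\ell\le R}|\kappa_\ell|\asymp w\big(|\mu||U|+|\mu|^4+|U|^2\big).$$

For small $t$, the set where the bracket is at most $t$ has volume
$$\asymp\int_0^{t^{1/4}}x^{d-1}\min(t^{1/2},t/x)^q\,dx\asymp t^{p/2},$$
because $q>d$. Integrating in $w$ gives
$$\int_0^{1/2}w^{\alpha-1}\min(1,\delta/w)^{p/2}\,dw\asymp\delta^{\min(\alpha,p/2)}\,T^{\mathbf 1\{\alpha=p/2\}}.$$
Combining this with (7) and Lemma 4 completes the proof. ∎

When $d=1$, the volume in the last argument is $\asymp t\log(1/t)$ instead. This gives an independent check of Theorem 1 for $r=1$, including the factor $\log^2n$ at $\alpha=1$.
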